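# Brownian motion on collapsed limits of Ricci flows: constancy of the dimension and rectifiability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study limits, in the sense of Bamler, of Ricci flows on closed $n$-manifolds, assuming neither non-collapsing nor any curvature bound. We prove that every such limit has an integer dimension $k\le n$. Almost every time slice is $k$-rectifiable, and at almost every point the only tangent flow is the Brownian motion on $\mathbb R^k$. The integer $k$ is independent of the point and of the time, and it equals $n$ exactly in the non-collapsed case. The assertion on tangent flows also holds for limits of super Ricci flows, with $k$ depending on time. The proof combines two inequalities for the mutual information of the Brownian motion with the coupling by reflection.

## 1. Introduction

Seen through its Brownian motion, a Ricci flow resembles a manifold of nonnegative Ricci curvature. Heat distributions contract in the Wasserstein distance [18], and Brownian particles can be coupled by parallel transport or by reflection with the Euclidean estimates [2, 16]. No curvature bound enters these results, which makes them suitable for describing flows on singular spaces [18, 21]. Bamler [4] used estimates of this kind to prove that every sequence of Ricci flows of a fixed dimension has a convergent subsequence. Our purpose is to describe the limits.

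For manifolds with a lower Ricci bound, Cheeger and Colding [7] showed that limit spaces are rectifiable and have Euclidean tangent cones almost everywhere. Colding and Naber [8] showed that the dimension of these cones is constant. Both results allow collapsing. For Ricci flows, the existing structure theory [5, 10] requires non-collapsing, while collapsed flows have been studied under curvature bounds (see [17], for instance). As far as we know, the general case has remained open.

Let $M$ be a closed connected $n$-manifold, let $o\in M$, and let $g(t)$, $t\in[0,1]$, be a smooth family of metrics. We call $(M,g,o)$ a *super Ricci flow* if
$$\partial_t g(t)\le 2\operatorname{Ric}_{g(t)},\tag{1.1}$$
and a *Ricci flow* if equality holds. As in [16], time is reversed from the usual convention, so that the diffusion $X$ generated by $\Delta_{g(t)}$ runs forward from $X_0=o$. We write $\mu_t$ both for the law of $X_t$ and for its density. The *Nash entropy* is
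$$\mathcal N(s)=-\int\log\mu_s\,d\mu_s-\frac n2\log(4\pi es).$$
A sequence of Ricci flows is *non-collapsed* if $\inf_i\mathcal N^i(s)>-\infty$ for each $s\in(0,1)$.

A limit in the sense of [4] is a *metric flow* $\mathcal X$, that is, a family of metric measure spaces $(\mathcal X_t,d_t,\mu_t)$ linked by Markov kernels. A *tangent flow* at $x\in\mathcal X_t$ is a limit of diffusive blow-ups of the process started from $x$. We recall these notions in Section 2. A measure is *$k$-rectifiable* if it is absolutely continuous with respect to the Hausdorff measure $\mathcal H^k$ and is concentrated on countably many Lipschitz images of subsets of $\mathbb R^k$.

**Theorem 1.1.** *Let $\mathcal X$ be a limit of $n$-dimensional Ricci flows $(M^i,g^i,o^i)$. There is an integer $k\in\{0,\dots,n\}$ with the following properties.*

1. *For almost every $t$ and $\mu_t$-almost every $x\in\mathcal X_t$, every tangent flow at $x$ is $\mathbb R^k$.*
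2. *For almost every $t$, the measure $\mu_t$ on $(\mathcal X_t,d_t)$ is $k$-rectifiable.*
3. *If $k=n$, the sequence is non-collapsed. If $k<n$, then $\mathcal N^i(s)\to-\infty$ for each $s\in(0,1)$.*

Constancy of the dimension in space needs only the inequality (1.1).

**Theorem 1.2.** *Let $\mathcal X$ be a limit of $n$-dimensional super Ricci flows. For almost every $t$ there is an integer $k(t)\in\{0,\dots,n\}$ such that, at $\mu_t$-almost every $x\in\mathcal X_t$, every tangent flow is $\mathbb R^{k(t)}$.*

Flat tori show that every value of $k$ occurs. In Theorem 1.2 the dimension can depend on time. Indeed, let $g$ be a flat metric on a torus and put $g^i(t)=\varphi_i(t)g$, where the positive nonincreasing functions $\varphi_i$ tend to $1$ for $t<1/2$ and to $0$ for $t>1/2$. Then $k(t)$ jumps from $n$ to $0$.

Theorem 1.1 excludes such a jump for Ricci flows. It can be read as a counterpart of Perelman's no local collapsing theorem [20] for flows which are already collapsed: they cannot lose a further dimension in finite time.

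The time slices of a Ricci flow have no uniform lower Ricci bound, so volume comparison and the splitting theorem are not available. We work instead with the mutual information $I_{t,s}$ of $X_t$ and $X_s$. On $\mathbb R^k$ it equals $\frac k2\log\frac{s}{s-t}$, so the dimension is the coefficient of a logarithmic divergence. On a Ricci flow we will prove
$$\big|(\partial_t+\partial_s)I_{t,s}\big|^2\le(\mathcal F_t-\mathcal F_s)\,\big|\partial_sI_{t,s}\big|,\tag{1.2}$$
where $\mathcal F_t$ is Perelman's energy of $\mu_t$. Equality holds on $\mathbb R^n$. The two factors on the right are typically of order $s-t$ and $(s-t)^{-1}$. Thus the information diverges as $s-t\to0$ while its derivative under time translation stays bounded, and the coefficient cannot vary in time. A companion inequality, valid under (1.1), prevents it from varying in space.

We make no claim about the size of the singular set or the smoothness of its complement. We prove rectifiability only for Ricci flows.

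After a comparison with earlier methods, Section 2 collects estimates for the transition kernel. Section 3 defines the dimension analytically and proves its constancy. Section 4 identifies the tangent flows, and Section 5 treats rectifiability and the Nash entropy.

### 1.1. Existing arguments on the dimension of limit spaces

The results of [7] were extended to RCD spaces by Mondino and Naber [19]. Constancy of the dimension is proved in [8] through Hölder continuity of tangent cones along geodesics. Bruè and Semola [6] proved it for RCD spaces through the regularity of flows of Sobolev vector fields. All these arguments use the doubling property of a fixed space. We take from [6] the principle that the dimension is constant when a logarithmically divergent quantity has a bounded derivative along sufficiently many vector fields. Our implementation needs no flow maps and no maximal functions. For static metrics of nonnegative Ricci curvature, Theorem 1.2 is a form of the theorem of [8], which we do not use.

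Bamler's theory [5] starts from the fact that a bounded monotone entropy is almost constant at most scales. This is lost when the Nash entropy diverges. We do use several of his estimates from [3] which hold regardless of collapsing.

One of our tools is the Fisher information metric of the heat kernel. Its upper bound and its relation to the Nash entropy appear in [3]. For recent geometric applications see [12, 15], and the references in [15] for the Ricci flow. We claim no novelty for its basic properties, which are collected in Lemma 2.1. The new ingredients are the two inequalities in Lemma 3.3 and the way in which information bounds are turned into geometry in Sections 4 and 5.

## 2. Properties of the transition kernel

Let $(M,g,o)$ be a super Ricci flow, with distances $d_t$. For $t<s$ we write $\tau=s-t$. Let $p_{t,s}(x)$ be the transition law of $X$, let $p_{t,s}(x,y)$ be its density with respect to the volume of $g(s)$, and let $P_{t,s}$ be the transition operator. The letter $C$ denotes constants which may depend on $n$ and on fixed parameters, but not on the flow.

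Put $L=\partial_t+\Delta_{g(t)}$. The function $u=P_{\cdot,s}f$ solves $Lu=0$. The Bochner formula and (1.1) give
$$Lu^2=2|\nabla u|^2,\qquad L|\nabla u|^2\ge2|\nabla^2u|^2,\qquad L(u\log u)=\frac{|\nabla u|^2}{u},\qquad L\frac{|\nabla u|^2}{u}\ge0,\tag{2.1}$$
where $u>0$ in the last two formulas. Hence the variance and the entropy of $f$ under $p_{t,s}(x)$ are
$$\operatorname{Var}f=2\int_t^sP_{t,t'}|\nabla u|^2(x)\,dt',\qquad \operatorname{Ent}f=\int_t^sP_{t,t'}\frac{|\nabla u|^2}{u}(x)\,dt',\tag{2.2}$$
and both integrands are nondecreasing in $t'$. In particular we have the Poincaré inequality of [14] and its reverse:
$$2\tau|\nabla P_{t,s}f|^2\le\operatorname{Var}f\le2\tau P_{t,s}|\nabla f|^2.\tag{2.3}$$

The couplings by parallel transport and by reflection [16, Theorems 5.1 and 4.1] give, in our normalization of the generator,
$$|\nabla P_{t,s}f|\le P_{t,s}|\nabla f|,\qquad \|p_{t,s}(x)-p_{t,s}(x')\|_{\rm TV}\le\chi\Big(\frac{d_t(x,x')}{2\sqrt{2\tau}}\Big).\tag{2.4}$$
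Here $\chi(a)$ is the standard Gaussian measure of $[-a,a]$. The second bound is an equality on Euclidean space. By [3, Section 3] there is a dimensional constant $H_n$ with
$$\iint d_s^2\;dp_{t,s}(x)\,dp_{t,s}(x)\le H_n\tau.\tag{2.5}$$

On a Ricci flow with scalar curvature $R$ we also have
$$R_{g(s)}\ge-\frac n{2(1-s)},\qquad\int\big(|\nabla_y\log p_{t,s}(x,y)|^2+R\big)\,dp_{t,s}(x)\le\frac n{2\tau}.\tag{2.6}$$
Moreover, the Nash entropy based at any point is nonpositive and nonincreasing. For these facts see [20] and [3, Section 5].

For $v\in T_xM$ let $S_v(y)=\partial_v\log p_{t,s}(\cdot,y)$ be the *score*. Define
$$G_{t,s}(v,w)=2\tau\int S_vS_w\,dp_{t,s}(x),\qquad D_{t,s}=\operatorname{tr}G_{t,s}.$$
We regard $G_{t,s}(x)$ as a symmetric operator by means of $g(t)$. Its eigenvalues are denoted by $\lambda_1\ge\dots\ge\lambda_n$, and we set $\lambda_0=1$.

**Lemma 2.1.** *For $t<t'<s$ the following hold.*

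1. $0\le G_{t,s}\le G_{t,t'}\le1$. *In particular $D_{t,s}\le n$.*
2. $D_{t,s}/(s-t)\le P_{t,t'}D_{t',s}/(s-t')$.
3. $\Lambda(v):=\log\int e^{S_v}dp_{t,s}(x)\le|v|^2/(4\tau)$.

*Proof.* Since $\partial_vP_{t,s}f$ is the covariance of $f$ and $S_v$,
$$G_{t,s}(v,v)=\sup_f\Big\{2\partial_vP_{t,s}f-\frac{\operatorname{Var}f}{2\tau}\Big\}.$$
By (2.2), $\operatorname{Var}f/(2\tau)$ is the mean of a nondecreasing function over $[t,s]$. It is therefore at least $|\nabla P_{t,s}f|^2$, and it does not increase when $(s,f)$ is replaced by $(t',P_{t',s}f)$. This proves (1).

For (2), apply the last inequality in (2.1) to $u=p_{\cdot,s}(\cdot,y)$ and integrate in $y$.

For (3), take $f=e^{S_v-\Lambda(v)}$, so that $P_{t,s}f(x)=1$. By (2.2),
$$\Lambda(v)=\partial_vP_{t,s}f-\operatorname{Ent}f\le|v|\,|\nabla P_{t,s}f|-\tau|\nabla P_{t,s}f|^2\le\frac{|v|^2}{4\tau}.\qquad\square$$

The next lemma will force the eigenvalues towards $0$ and $1$ at small scales.

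**Lemma 2.2.** *For $t<t'<s$,*
$$\operatorname{tr}\big[(1-G_{t,t'})G_{t,s}\big]\le\frac{s-t}{s-t'}P_{t,t'}D_{t',s}-D_{t,s}+C\sqrt{\frac{t'-t}{s-t}},$$
*where $C$ depends only on $n$.*

*Proof.* Let $\tau'=t'-t$, and let $S'$ and $\Lambda'$ refer to $p_{t,t'}(x)$. We have
$$\Lambda'(v)\le\frac{G_{t,t'}(v,v)}{4\tau'}+C\frac{|v|^3}{\tau'^{3/2}}.$$
For $|v|^2\ge\tau'$ this is immediate from Lemma 2.1(3). For $|v|^2\le\tau'$ it follows from the same bound and $e^a\le1+a+a^2/2+|a|^3e^{|a|}$.

Let $u>0$ solve $Lu=0$. The entropy inequality and (2.2) give, at $(t,x)$,
$$\partial_vu=\int uS'_v\,dp_{t,t'}(x)\le\tau'P_{t,t'}\frac{|\nabla u|^2}{u}+u\,\Lambda'(v).$$
With $v=2\tau'\nabla\log u$ this becomes
$$\frac{\langle(1-G_{t,t'})\nabla u,\nabla u\rangle}{u}\le P_{t,t'}\frac{|\nabla u|^2}{u}-\frac{|\nabla u|^2}{u}+C\sqrt{\tau'}\,u\,|\nabla\log u|^3.$$
Take $u=p_{\cdot,s}(\cdot,y)$, integrate in $y$, and multiply by $2\tau$. The integral of $u|\nabla\log u|^3$ is at most $C\tau^{-3/2}$ by Lemma 2.1(3). $\square$

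We finally recall what we need from [4, Sections 3 and 5–7]. The slices of a metric flow are complete separable metric spaces. Its kernels $p_{t,s}$ satisfy the Chapman–Kolmogorov equation and carry $\mu_t$ to $\mu_s$. The map $x\mapsto p_{t,s}(x)$ is $1$-Lipschitz for the Wasserstein distance $W_1$. We always take $\mathcal X_t=\operatorname{supp}\mu_t$.

Convergence means $\mathbb F$-convergence. If $\mathcal X^i\to\mathcal X$, then there are:

- complete separable metric spaces $Z_t$ containing $\mathcal X_t$ and all $\mathcal X^i_t$ isometrically;
- sets of times $E_i$ whose Lebesgue measure $|E_i|$ tends to $0$;
- couplings $q^i_t$ of $\mu^i_t$ and $\mu_t$,

such that, with $p_{t,t}(x)=\delta_x$,
$$\sup_{t\le s,\ t,s\notin E_i}\int W_1\big(p^i_{t,s}(x),p_{t,s}(y)\big)\,dq^i_t(x,y)\to0.\tag{2.7}$$
We pass to a subsequence with $\sum|E_i|<\infty$. The set $\mathcal T$ of times lying in only finitely many $E_i$ then has full measure.

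**Lemma 2.3.** *Let $t<s$ belong to $\mathcal T$. Then $\mu^i_t\to\mu_t$ weakly. If $x^i\in\mathcal X^i_t$ converge to $x\in\mathcal X_t$, then $p^i_{t,s}(x^i)\to p_{t,s}(x)$ weakly. Consequently, finite-dimensional distributions at times in $\mathcal T$ converge, both for the processes with marginals $\mu^i$ and for those started from $x^i$.*

*Proof.* The case $s=t$ of (2.7) gives the first assertion. Every ball around $x$ has positive $\mu_t$-measure. Hence (2.7) provides $y^i\in\mathcal X^i_t$ and $z^i\in\mathcal X_t$, both tending to $x$, with $W_1(p^i_{t,s}(y^i),p_{t,s}(z^i))\to0$. The Lipschitz property of the kernels gives the second assertion. The last one follows by induction on the number of times. $\square$

A tangent flow at $x\in\mathcal X_t$ is a limit, on bounded time intervals, of the metric flows
$$\big(\mathcal X_{t+r^2\sigma},\ r^{-1}d_{t+r^2\sigma},\ p_{t,t+r^2\sigma}(x)\big)_{\sigma>0}$$
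along a sequence $r\downarrow0$. Such limits exist by [4]. We say that a tangent flow *is $\mathbb R^k$* if its slices, for almost all $\sigma$, can be identified isometrically with $\mathbb R^k$ so that its measures and kernels are those of the Brownian motion $B$ with generator $\Delta$ and $B_0=0$.

## 3. Dimension via mutual information

Consider a sequence of $n$-dimensional super Ricci flows. We often omit the index $i$. Inside an expectation, a function whose first time index is $t$ is evaluated at $X_t$.

**Theorem 3.1.** *After passing to a subsequence, there is a Borel function $k$ on $(0,1)$ such that, for almost every $t$, we have $k(t)\in\{0,\dots,n\}$ and*
$$\lim_{i\to\infty}\mathbb E\big(D_{t,s}-k(t)\big)_+=0\quad\text{for every }s\in(t,1],\tag{3.1}$$
$$\lim_{s\downarrow t}\,\liminf_{i\to\infty}\mathbb E\,\lambda_{k(t)}(G_{t,s})=1.\tag{3.2}$$
*For a sequence of Ricci flows, $k$ is almost everywhere constant.*

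To define $k$, put $\bar D^i(t,s)=\mathbb ED_{t,s}$. By Lemma 2.1, this is nonincreasing in $s$, and $\bar D^i(t,s)/(s-t)$ is nondecreasing in $t$. By Helly's theorem we may assume that $\bar D^i(t,s)\to\bar D(t,s)$ for all rational $s$ and all $t<s$. Set
$$k(t)=\sup\{\bar D(t,s):s\in\mathbb Q,\ t<s\le1\}.$$
Monotonicity in $s$ gives, for every $t$,
$$\limsup_i\bar D^i(t,s)\le k(t),\qquad\lim_{s\downarrow t}\liminf_i\bar D^i(t,s)=k(t).\tag{3.3}$$

Most of this section is devoted to the following assertion.

**Proposition 3.2.** *Let $t_0\in[0,1)$ and $\zeta\in C_c^\infty((t_0,1))$. Let $\xi=\xi^i$ be a measurable function of $X_{t_0}$ with $|\xi|\le1$. Suppose that either*

- *(a) $\mathbb E\xi=0$, or*
- *(b) the flows are Ricci flows, $\xi=1$, and $\int\zeta\,dt=0$.*

*Then*
$$\lim_{\tau\downarrow0}\limsup_{i\to\infty}\Big|\int\zeta(t)\,\mathbb E[\xi D_{t,t+\tau}]\,dt\Big|=0.$$

We first deduce the theorem from it.

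*Proof of Theorem 3.1.* Let $t_0$ be a Lebesgue point of $k$ and let $t_0<b<s$. Choose $\zeta\in C_c^\infty((t_0,b))$ with $0\le\zeta\le2/(b-t_0)$ and $\int\zeta=1$. Let $A=A^i$ be an event determined by $X_{t_0}$. For $t\in(t_0,b)$ and $\tau<s-b$, Lemma 2.1 gives
$$\mathbb E[1_AD_{t,t+\tau}]\ge\mathbb E[1_AD_{t,s}]\ge\frac{s-b}{s-t_0}\,\mathbb E[1_AD_{t_0,s}].$$
Apply case (a) to $\xi=1_A-\mathbb P(A)$ and use (3.3). This yields
$$\limsup_i\mathbb E\Big[1_A\Big(\frac{s-b}{s-t_0}D_{t_0,s}-\int\zeta k\,dt\Big)\Big]\le0.$$
Take for $A$ the event that the expression in parentheses is positive, and let $b\downarrow t_0$. We obtain (3.1) at $t_0$.

Now let $t$ be a Lebesgue point of $k$ at which $\bar D(\cdot,s)$ is continuous for every rational $s>t$. Almost every $t$ has these properties. For $t<t'<s$ we have
$$\operatorname{tr}(G_{t,s}-G_{t,s}^2)\le\operatorname{tr}\big[(1-G_{t,t'})G_{t,s}\big]+D_{t,t'}-D_{t,s}.$$
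Take expectations, apply Lemma 2.2, and let first $i\to\infty$ and then $t'\downarrow t$. For rational $s$ this gives the first of the inequalities
$$\limsup_i\mathbb E\operatorname{tr}(G_{t,s}-G_{t,s}^2)\le k(t)-\bar D(t,s),\qquad\limsup_i\mathbb E|D_{t,s}-k(t)|\le k(t)-\bar D(t,s).$$
The second follows from (3.1). The right-hand sides tend to $0$ as $s\downarrow t$.

The number of eigenvalues of $G=G_{t,s}$ in $[1/2,1]$ differs from $\operatorname{tr}G$ by at most $2\operatorname{tr}(G-G^2)$. Each of these eigenvalues is at least $1-2\operatorname{tr}(G-G^2)$. Hence $k(t)$ is an integer and (3.2) holds.

For Ricci flows, case (b) and (3.3) show that $\int\zeta k=0$ whenever $\int\zeta=0$. Thus $k$ is almost everywhere constant. $\square$

### 3.1. Two inequalities for the information

For $t<s$ define
$$h_{t,s}(x,y)=\frac{p_{t,s}(x,y)}{\mu_s(y)},\qquad\eta_{t,s}(x)=\int\log h_{t,s}(x,\cdot)\,dp_{t,s}(x)\ge0,$$
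$$I_{t,s}=\mathbb E\,\eta_{t,s},\qquad J_{t,s}=\mathbb E\,|\nabla_y\log h_{t,s}|^2(X_t,X_s).$$
Thus $I_{t,s}$ is the mutual information $I(X_t;X_s)$. The third formula in (2.1) and the usual formula for the dissipation of relative entropy give
$$L\eta_{\cdot,s}=\frac{D_{t,s}}{2(s-t)},\qquad\partial_sI_{t,s}=-J_{t,s}.\tag{3.4}$$
Since $\eta_{0,s}(o)=0$, it follows that
$$I_{t,s}=\int_0^t\frac{\mathbb ED_{t',s}}{2(s-t')}\,dt'\le\frac n2\log\frac s{s-t}.\tag{3.5}$$

We need two energies. Perelman's energy is
$$\mathcal F_t=\int\big(|\nabla\log\mu_t|^2+R\big)\,d\mu_t.$$
On a Ricci flow, (2.6) bounds it uniformly on compact subintervals of $(0,1)$.

Next let $\xi$ be as in case (a), and let $t>t_0$. The function $\mathbb E[\xi\mid X_t=\cdot\,]$ is smooth and has mean zero under $\mu_t$. Solving a Poisson equation on $M$, we find a smooth $\psi_t$ such that
$$\mathbb E[\xi f(X_t)]=\int\langle\nabla\psi_t,\nabla f\rangle\,d\mu_t\qquad\text{for all }f\in C^\infty(M).\tag{3.6}$$
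Put $\mathcal E_t=\int|\nabla\psi_t|^2d\mu_t$. Taking $f=\psi_t$ and using (2.3), we get $\mathcal E_t\le\sqrt{2t\mathcal E_t}$. Hence $\mathcal E_t\le2$.

**Lemma 3.3.** *Let $t_0<t<s$.*

1. *On a super Ricci flow, with $\xi$ as in case (a), we have $\mathcal E_t\ge\mathcal E_s$ and*
$$\big(\mathbb E[\xi\eta_{t,s}]\big)^2\le(\mathcal E_t-\mathcal E_s)\,J_{t,s}.$$
2. *On a Ricci flow, we have $\mathcal F_t\ge\mathcal F_s$ and*
$$\big((\partial_t+\partial_s)I_{t,s}\big)^2\le(\mathcal F_t-\mathcal F_s)\,J_{t,s}.$$

*Proof.* For a function $f$ and a real number $c$, put
$$Q(f,c)=|\nabla f|^2+2c\,\Delta f-c^2R.$$
On a Ricci flow, $Lu=0$ implies $L\Delta u=-2\langle\operatorname{Ric},\nabla^2u\rangle$. Also $LR=-2|\operatorname{Ric}|^2$. Hence
$$LQ(u,c)=2|\nabla^2u-c\operatorname{Ric}|^2\ge0.$$
This is a dual form of Perelman's monotonicity formula; compare [11]. On a super Ricci flow we allow only $c=0$, and then $LQ(u,0)\ge0$ by (2.1). In both cases, for each $x$,
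$$b_x(f,c)=P_{t,s}\big[Q(f,c)\big](x)-Q(P_{t,s}f,c)(x)$$
is a nonnegative quadratic form in $(f,c)$. We denote its polarization by $b_x(\cdot\,;\cdot)$. Let $(\cdot,\cdot)$ and $\|\cdot\|$ be the inner product and the norm of $L^2(\mu_t)$.

Write $\eta=\eta_{t,s}$, $h=h_{t,s}$ and $\phi_x=\log h(x,\cdot)$. We differentiate $P_{t,s}\phi_x$ with $\phi_x$ held fixed and then evaluate at $x$. Since $p_{t,s}(x)$ has total mass one, this gives
$$\nabla P_{t,s}\phi_x(x)=\nabla\eta(x),\qquad\Delta P_{t,s}\phi_x(x)=\Delta\eta(x)-\frac{D_{t,s}(x)}{2\tau}.\tag{3.7}$$
In particular,
$$\int b_x(\phi_x,0)\,d\mu_t(x)+\|\nabla\eta\|^2=J_{t,s}.$$

For (1), take $c=0$ and $\psi$ from (3.6). For (2), take $c=1$, $\psi_t=\log\mu_t$ and $\psi_s=\log\mu_s$. In both cases set
$$u=P_{t,s}\psi_s,\qquad w=\psi_t-u,\qquad\beta=\int b_x\big((\psi_s,c);(\phi_x,0)\big)\,d\mu_t(x).$$
The Cauchy–Schwarz inequality yields
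$$\big(\beta-(\nabla w,\nabla\eta)\big)^2\le\Theta\,J_{t,s},\qquad\Theta:=\int b_x(\psi_s,c)\,d\mu_t(x)+\|\nabla w\|^2\ge0.\tag{3.8}$$
It remains to compute $\Theta$ and $\beta$.

In case (1), the Markov property gives
$$(\nabla\psi_t,\nabla u)=\mathbb E[\xi u(X_t)]=\mathbb E[\xi\psi_s(X_s)]=\mathcal E_s.$$
Therefore
$$\Theta=\big(\mathcal E_s-\|\nabla u\|^2\big)+\big(\mathcal E_t-2\mathcal E_s+\|\nabla u\|^2\big)=\mathcal E_t-\mathcal E_s.$$
Since $\int h(x,y)\,d\mu_t(x)=1$ for every $y$, we also have
$$\int P_{t,s}\langle\nabla\psi_s,\nabla\phi_x\rangle(x)\,d\mu_t(x)=\iint\langle\nabla\psi_s,\nabla_yh\rangle\,d\mu_t(x)\,d\mu_s(y)=0.$$
Hence $\beta=-(\nabla u,\nabla\eta)$, and $\beta-(\nabla w,\nabla\eta)=-(\nabla\psi_t,\nabla\eta)=-\mathbb E[\xi\eta]$.

In case (2), integration by parts gives
$$\int Q(\psi_s,1)\,d\mu_s=-\mathcal F_s,\qquad\int Q(u,1)\,d\mu_t=\|\nabla w\|^2-\mathcal F_t.$$
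Thus $\Theta=\mathcal F_t-\mathcal F_s$. Another integration by parts gives
$$\int P_{t,s}\big[\langle\nabla\psi_s,\nabla\phi_x\rangle+\Delta\phi_x\big](x)\,d\mu_t(x)=-J_{t,s}.$$
By (3.4), (3.5) and (3.7),
$$\beta=-J_{t,s}-\int\Big(\langle\nabla u,\nabla\eta\rangle+\Delta\eta-\frac{D_{t,s}}{2\tau}\Big)d\mu_t=(\partial_t+\partial_s)I_{t,s}+(\nabla w,\nabla\eta).$$
In both cases (3.8) is the asserted inequality. $\square$

### 3.2. Averaging over scales

*Proof of Proposition 3.2.* Let $\zeta$ be supported in $[a,b]$. Fix $\tau_0>0$ with $t_0<a-\tau_0$ and $b+\tau_0<1$. For $\tau\le\tau_0$ put
$$m(\tau)=\int\zeta(t)\,\mathbb E[\xi D_{t,t+\tau}]\,dt,\qquad Y(\tau)=\int\zeta(s)\,\mathbb E[\xi\eta_{s-\tau,s}]\,ds.$$
By (3.4) and the Itô formula,
$$Y(\tau)-Y(\tau_0)=\int_\tau^{\tau_0}\frac{d\sigma}{2\sigma}\int\zeta(t+\sigma)\,\mathbb E[\xi D_{t,t+\sigma}]\,dt.$$
The function $\zeta$ is Lipschitz, $D\le n$, and $|Y(\tau_0)|\le C$ by (3.5). Therefore
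$$\Big|Y(\tau)-\int_\tau^{\tau_0}m(\sigma)\frac{d\sigma}{2\sigma}\Big|\le C.\tag{3.9}$$

Let $0<\varepsilon<\min\{\tau_0,1/2\}$. The constants below do not depend on $\varepsilon$ or $i$. By (3.4) and (3.5),
$$\int_{\varepsilon^2}^{\varepsilon}\int_{a-\tau_0}^bJ_{t,t+\tau}\,dt\,d\tau\le\int_{a-\tau_0}^bI_{t,t+\varepsilon^2}\,dt\le C\log\frac1\varepsilon.$$
Hence there is $\tau_*=\tau_*^i\in[\varepsilon^2,\varepsilon]$ with
$$\int_{a-\tau_0}^bJ_{t,t+\tau_*}\,dt\le\frac C{\tau_*}.$$
Since $\mathcal E$ is monotone and bounded, the integral of $\mathcal E_t-\mathcal E_{t+\tau_*}$ over the same interval is at most $C\tau_*$. The same holds for $\mathcal F$ on a Ricci flow.

Now apply Lemma 3.3 and the Cauchy–Schwarz inequality. In case (a) we get
$$\int_{a-\tau_0}^b\big|\mathbb E[\xi\eta_{t,t+\tau_*}]\big|\,dt\le C.$$
In case (b), the function $t\mapsto I_{t,t+\tau_*}$ has total variation at most $C$ on this interval, and $\int\zeta=0$. In either case $|Y(\tau_*)|\le C$. By (3.9),
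$$\Big|\int_{\tau_*}^{\tau_0}m(\sigma)\frac{d\sigma}\sigma\Big|\le C.\tag{3.10}$$

Fix $\tau\in(\varepsilon,\tau_0)$. For $\sigma\in[\varepsilon^2,\tau]$, Lemma 2.1(1) gives
$$|m(\sigma)-m(\tau)|\le\int|\zeta(t)|\big(\bar D^i(t,t+\varepsilon^2)-\bar D^i(t,t+\tau)\big)\,dt.$$
By (3.3), the upper limit of the right-hand side as $i\to\infty$ is at most
$$\omega(\tau):=\int|\zeta(t)|\big(k(t)-\liminf_i\bar D^i(t,t+\tau)\big)\,dt,$$
and $\omega(\tau)\to0$ as $\tau\downarrow0$. Splitting the integral in (3.10) at $\tau$, we obtain
$$\limsup_i|m(\tau)|\le\omega(\tau)+\frac{C+C\log(\tau_0/\tau)}{\log(\tau/\varepsilon)}.$$
Let $\varepsilon\downarrow0$ and then $\tau\downarrow0$. $\square$

## 4. Tangent flows

We first show that bounds of the kind obtained in Theorem 3.1 characterize the Euclidean Brownian motion.

**Lemma 4.1.** *Let $k\in\{0,\dots,n\}$. Suppose that a sequence of super Ricci flows satisfies*
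$$\lambda_k\big(G_{0,1}(o^i)\big)\to1,\qquad\limsup_iI_{t,s}\le\frac k2\log\frac s{s-t}\quad(0<t<s<1).\tag{4.1}$$
*Then there are maps $U^i:[0,1]\times M^i\to\mathbb R^k$ such that $B^i_t=U^i(t,X_t)$ converges in law to $B$. Moreover, if $X'$ is an independent copy of $X$, then for each $s\in(0,1)$*
$$d_s(X_s,X'_s)-\big|U^i(s,X_s)-U^i(s,X'_s)\big|\to0\quad\text{in probability.}\tag{4.2}$$

*Proof.* **Step 1: coordinates.** Let $e_1,\dots,e_k$ be orthonormal eigenvectors for the $k$ largest eigenvalues of $G=G_{0,1}(o^i)$. For a unit vector $v$ in their span, let $u_v=P_{\cdot,1}(2S_v)$, where $S_v$ is the score of $p_{0,1}(o^i)$. Then
$$u_v(0,o^i)=0,\qquad\nabla u_v(0,o^i)=Gv,\qquad\int_0^1\mathbb E|\nabla u_v|^2dt=G(v,v)\le1,$$
where the last identity comes from (2.2). By (2.4) we have $\mathbb E|\nabla u_v|\ge|Gv|$ at every time. Hence
$$\int_0^1\mathbb E\big(|\nabla u_v|-1\big)^2dt\le2-2|Gv|\to0.$$
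Set $U^i=(u_{e_1},\dots,u_{e_k})$. By polarization,
$$\mathbb E\int_0^1\sum_{a,b}\big|\langle\nabla u_{e_a},\nabla u_{e_b}\rangle-\delta_{ab}\big|\,dt\to0.\tag{4.3}$$
The martingale central limit theorem [9, Theorem 7.1.4] shows that $B^i\to B$ in law.

**Step 2: the lower bound for the distance.** Suppose that the negative part of the expression in (4.2) does not tend to $0$ in probability. By (4.3) and tightness we can select, along a subsequence, points $x^i,x'^i$ with the following two properties. First,
$$U^i(s,x^i)\to z,\qquad U^i(s,x'^i)\to z',\qquad d_s(x^i,x'^i)\to\delta<|z-z'|.$$
Second, (4.3) holds on $[s,1]$ for the diffusion started at time $s$ from either point.

By the central limit theorem again, the images of $p_{s,1}(x^i)$ and $p_{s,1}(x'^i)$ under $U^i(1,\cdot)$ converge to the Gaussian laws with means $z,z'$ and covariance $2(1-s)\mathrm{Id}$. Total variation does not increase under a map, and it is lower semicontinuous. The bound (2.4) from the coupling by reflection therefore gives
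$$\chi\Big(\frac{|z-z'|}{2\sqrt{2(1-s)}}\Big)\le\chi\Big(\frac{\delta}{2\sqrt{2(1-s)}}\Big).$$
This contradicts $\delta<|z-z'|$.

**Step 3: Lipschitz functions.** We claim that, for any $1$-Lipschitz functions $f^i$ on $(M^i,d_s)$,
$$\Big(|f^i(X_s)-f^i(X'_s)|-|U^i(s,X_s)-U^i(s,X'_s)|\Big)_+\to0\quad\text{in probability.}\tag{4.4}$$

The martingales $N^i_t=P_{t,s}f^i(X_t)-P_{0,s}f^i(o^i)$, $t\le s$, satisfy $d\langle N^i\rangle\le2\,dt$. Thus $(B^i,N^i)$ is tight. Let $(B,N)$ be a subsequential limit. By uniform integrability, $B$ and $N$ are martingales for their joint filtration, and $2t-N_t^2$ is a submartingale. In particular $d\langle N\rangle\le2\,dt$.

Mutual information does not increase under maps and is lower semicontinuous under weak convergence. For $0<t<s$, (4.1) therefore gives
$$I\big((B_t,N_t);(B_s,N_s)\big)\le\frac k2\log\frac s{s-t}=I(B_t;B_s)\le I\big(B_t;(B_s,N_s)\big).$$
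By the chain rule for mutual information, $N_t$ and $(B_s,N_s)$ are conditionally independent given $B_t$. Hence
$$N_t=\mathbb E[N_s\mid B_t,N_t]=\mathbb E[N_s\mid B_t]=:\varphi(t,B_t).$$

Since $N$ is a square integrable martingale, $\varphi$ has a version which is a smooth solution of the backward heat equation on $(0,s)\times\mathbb R^k$. The bound on $\langle N\rangle$ gives $|\nabla\varphi|\le1$. Two independent copies thus satisfy $|N_t-N_t'|\le|B_t-B_t'|$ for $t<s$, and by continuity for $t=s$. This proves (4.4). Since the $f^i$ were arbitrary, the convergence is uniform over $1$-Lipschitz functions.

**Step 4: the upper bound for the distance.** Fix $\varepsilon>0$. Let $A^i$ be the set of triples $(x,x',y)$ with
$$|d_s(y,x)-d_s(y,x')|>|U^i(s,x)-U^i(s,x')|+\varepsilon.$$
By Step 3, $\mu_s^{\otimes3}(A^i)\to0$.

Fix $t<s$. Let $Y$ be a conditionally independent copy of $X_s$ given $X_t$, with $(X,Y)$ independent of $X'$. The relative entropy of the law of $(X_s,X_s',Y)$ with respect to $\mu_s^{\otimes3}$ is $I(X_s;Y)\le I_{t,s}$. By the entropy inequality,
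$$\mathbb P\big[(X_s,X_s',Y)\in A^i\big]\le\frac{I_{t,s}+\log2}{-\log\mu_s^{\otimes3}(A^i)}\to0.$$
Outside this event,
$$d_s(X_s,X_s')\le|U^i(s,X_s)-U^i(s,X_s')|+\varepsilon+2d_s(X_s,Y).$$
By (2.5), $\mathbb E\,d_s(X_s,Y)^2\le H_n(s-t)$. Letting $t\uparrow s$ and $\varepsilon\downarrow0$ completes the proof. $\square$

*Proof of Theorem 1.2 and of Theorem 1.1(1).* Pass to a subsequence as in Theorem 3.1. Fix $t\in\mathcal T$ which is a Lebesgue point of $k(\cdot)$ and satisfies the conclusions of that theorem.

For $t<t'<s$, let $I^x_{t',s}$ be the mutual information of $X_{t'}$ and $X_s$ for the diffusion started from $x$ at time $t$. By (3.5) with this base point,
$$I^x_{t',s}=\int_t^{t'}\frac{P_{t,\theta}D_{\theta,s}(x)}{2(s-\theta)}\,d\theta.$$

Consider the random vector consisting of $X^i_t\in Z_t$ and the numbers $\lambda_{k(t)}(G_{t,s}(X^i_t))$ and $I^{X^i_t}_{t',s}$ for rational $t'<s$. Its first entry converges in law, and each other entry is bounded. By the Skorokhod representation we may assume that a subsequence converges almost surely. It then follows from (3.1) and (3.2) that, for $\mu_t$-almost every $x$, there are $x^i\to x$ with
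$$\lim_{s\downarrow t}\liminf_i\lambda_{k(t)}\big(G_{t,s}(x^i)\big)=1,\qquad\limsup_iI^{x^i}_{t',s}\le\int_t^{t'}\frac{k(\theta)}{2(s-\theta)}\,d\theta.\tag{4.5}$$
The first statement uses the monotonicity of $G_{t,s}$ in $s$. The second extends from rational to all $t'<s$, since $I^x_{t',s}$ is monotone in each time variable. Fix such an $x$, and write $k=k(t)$.

Let $\mathcal Y$ be a tangent flow at $x$, obtained along $r_m\downarrow0$. Let $\mathcal T'$ be a set of times of full measure on which Lemma 2.3 applies to this convergence. We may assume that $t+r_m^2\sigma\in\mathcal T$ whenever $\sigma\in\mathcal T'$ and $t+r_m^2\sigma<1$. For a finite set $\Sigma\subset\mathcal T'$, the *distance array* of a process is the collection of the mutual distances of a sequence of independent copies at the times in $\Sigma$.

We claim that the distance arrays of $\mathcal Y$ and of $B$ have the same law. By scaling we may assume $\Sigma\subset(0,1)$. Rescale the $i$-th flow by $r_m$ around $(t,x^i)$. Since $t$ is a Lebesgue point,
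$$\int_0^{\sigma'}\frac{k(t+r_m^2\theta)}{2(\sigma-\theta)}\,d\theta\to\frac k2\log\frac\sigma{\sigma-\sigma'}\qquad(0<\sigma'<\sigma).$$
By (4.5), if $i=i_m$ grows fast enough, the rescaled flows satisfy (4.1) for rational times, and hence for all times. By Lemma 4.1 their distance arrays converge in law to that of $B$. By Lemma 2.3, if $i_m$ grows fast enough, they also converge to that of $\mathcal Y$. This proves the claim.

We conclude by Gromov's reconstruction argument [13, Chapter 3½]. Couple the two sequences of independent copies so that their arrays agree. Almost surely, each sequence is equidistributed for its joint law at the times in $\Sigma$. Matching the sample points gives isometries $\iota_\sigma:\mathcal Y_\sigma\to\mathbb R^k$, $\sigma\in\Sigma$, which carry the joint law of the process $Y$ on $\mathcal Y$ to that of $B$.

It remains to make these isometries independent of $\Sigma$. Fix $\sigma_0\in\mathcal T'$. Each $\iota_\sigma$ is unique up to an orthogonal map. After composing with a common orthogonal map, we may therefore assume that $\iota_{\sigma_0}$ is the same for all $\Sigma\ni\sigma_0$. The identity
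$$\mathbb E[\iota_\sigma Y_\sigma\otimes\iota_{\sigma_0}Y_{\sigma_0}]=2\min\{\sigma,\sigma_0\}\,\mathrm{Id}$$
then determines $\iota_\sigma$ independently of $\Sigma$. Under these isometries the kernels of $\mathcal Y$ agree with those of $B$ almost everywhere, and by continuity everywhere. Thus $\mathcal Y$ is $\mathbb R^{k(t)}$. For Ricci flows, $k(t)$ is almost everywhere constant by Theorem 3.1. $\square$

In particular, $k$ is determined by $\mathcal X$ and does not depend on the subsequences chosen.

## 5. Rectifiability of the time slices

In this section the flows are Ricci flows, and $k$ is the constant given by Theorem 3.1. By (3.1) and (3.5),
$$\limsup_iI_{t,s}\le\frac k2\log\frac s{s-t}.\tag{5.1}$$
If $k=0$, Lemma 4.1 shows that $\mathcal X_s$ is a point for $s\in\mathcal T\cap(0,1)$, so Theorem 1.1(2) holds. We assume $k\ge1$ in the next two lemmas.

We use the metric currents of Ambrosio and Kirchheim [1]. The mass measure of a current $T$ is denoted by $\|T\|$, and $T$ is *normal* if $T$ and $\partial T$ have finite mass. We need three facts about normal $k$-currents in a complete separable metric space.

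- **(C1)** If the measures $\|T^i\|+\|\partial T^i\|$ are bounded and tight, then a subsequence of $T^i$ converges pointwise to a normal current $T$. Moreover $T^i(f,\pi^i)\to T(f,\pi)$ if the maps $\pi^i$ into $\mathbb R^k$ are uniformly bounded, uniformly Lipschitz, and converge pointwise to $\pi$ [1, Theorem 5.2 and Proposition 5.1].
- **(C2)** $\|T\|$ vanishes on $\mathcal H^k$-null Borel sets [1, Theorem 3.9].
- **(C3)** If $\|T\|$ is concentrated on a Borel set of $\sigma$-finite $\mathcal H^k$-measure, then $\|T\|$ is $k$-rectifiable [1, Theorem 8.7].

Choose a countable dense set $\mathcal S\subset\mathcal T$. For each $s'\in\mathcal S$, choose a countable family which is dense, for pointwise convergence, among the $1$-Lipschitz functions $Z_{s'}\to[-1,1]$. Enumerate all these functions as $f_\alpha$, with times $s_\alpha$, and put $u^i_\alpha=P_{\cdot,s_\alpha}f_\alpha$. By (2.1) and (2.4),
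$$|\nabla u^i_\alpha|\le1,\qquad\int_0^{s_\alpha}\mathbb E|\nabla^2u^i_\alpha|^2dt\le\frac12.$$
By Fatou's lemma, almost every $s$ satisfies
$$\liminf_i\sum_{\alpha:\,s_\alpha>s}2^{-\alpha}\int|\nabla^2u^i_\alpha|^2d\mu^i_s<\infty.$$

Fix such an $s\in\mathcal T\cap(0,1)$ at which (3.2) holds, and pass to a subsequence along which the sum is bounded. From now on we use only indices with $s_\alpha>s$, and we evaluate $u^i_\alpha$ at time $s$. By (2.6),
$$\int|\nabla\log\mu^i_s|^2d\mu^i_s\le C.\tag{5.2}$$

For a $k$-tuple of indices $\mathbf a=(\alpha_1,\dots,\alpha_k)$ put
$$u^i_{\mathbf a}=(u^i_{\alpha_1},\dots,u^i_{\alpha_k}),\qquad\Omega^i_{\mathbf a}=du^i_{\alpha_1}\wedge\dots\wedge du^i_{\alpha_k},\qquad\gamma^i_{\mathbf a}=|\Omega^i_{\mathbf a}|^2\le1.$$
Define a current on $Z_s$ by
$$T^i_{\mathbf a}(f,\pi)=\int_{M^i}f\,\langle\Omega^i_{\mathbf a},d\pi_1\wedge\dots\wedge d\pi_k\rangle\,d\mu^i_s.$$

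**Lemma 5.1.** *Along a subsequence, each $T^i_{\mathbf a}$ converges to a normal current $T_{\mathbf a}$ with $\|T_{\mathbf a}\|\le\mu_s$. A Borel set which is null for every $\|T_{\mathbf a}\|$ is $\mu_s$-null. Moreover, $\liminf_i\mathbb E\gamma^i_{\mathbf a}>0$ for some $\mathbf a$.*

*Proof.* We have $\|T^i_{\mathbf a}\|\le\mu^i_s$. Integration by parts gives
$$\|\partial T^i_{\mathbf a}\|\le C\Big(|\nabla\log\mu^i_s|+\sum_j|\nabla^2u^i_{\alpha_j}|\Big)\mu^i_s.\tag{5.3}$$
The function in parentheses is bounded in $L^2(\mu^i_s)$, and the measures $\mu^i_s$ are tight. Hence (C1) gives the first assertion.

Extend the $u^i_\alpha$ to $1$-Lipschitz functions $Z_s\to[-1,1]$. We may assume that they converge pointwise to functions $u_\alpha$. By the Skorokhod representation we may also assume that $X^i_s\to X_s$ and $\gamma^i_{\mathbf a}(X^i_s)\to\gamma_{\mathbf a}$ almost surely, and that $\lambda_k(G_{s,s'}(X^i_s))$ converges almost surely for each rational $s'>s$. By (C1),
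$$T_{\mathbf a}(f,u_{\mathbf a})=\mathbb E[f(X_s)\gamma_{\mathbf a}].$$
Hence $\mathbb E[1_A(X_s)\gamma_{\mathbf a}]\le\|T_{\mathbf a}\|(A)$ for every Borel set $A$. Both remaining assertions follow once we show that, almost surely, $\gamma_{\mathbf a}>0$ for some $\mathbf a$.

Fix a realization $x^i\to x$. By (3.2), almost surely there is a rational $s'>s$ with $\lambda_k(G_{s,s'}(x^i))\ge1/2$ for large $i$. Suppose that all $\gamma_{\mathbf a}$ vanish. Along a subsequence, the Gram matrix of the vectors $\nabla u^i_\alpha(x^i)$ converges entrywise to a matrix of rank $j<k$. So there are $j$ indices such that each of these vectors is at distance $o(1)$ from the span of the corresponding $j$ vectors. We can therefore choose unit vectors $v^i$ with
$$G_{s,s'}(v^i,v^i)\ge\tfrac12,\qquad\partial_{v^i}u^i_\alpha\to0\quad\text{for every }\alpha.\tag{5.4}$$

Let $S=S_{v^i}$ be the score of $p_{s,s'}(x^i)$. By the Cauchy–Schwarz inequality and Lemma 2.1(3),
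$$\partial_{v^i}P_{s,s'}(\operatorname{sgn}S)=\int|S|\,dp\ge\frac{(\int S^2dp)^2}{\int|S|^3dp}\ge c>0,\qquad p=p_{s,s'}(x^i).$$
Take $s''\in\mathcal S\cap(s,s')$. By (2.3), a fixed positive multiple $w^i$ of $P_{s'',s'}(\operatorname{sgn}S)$ is $1$-Lipschitz and bounded by $1$. Its derivative $\partial_{v^i}P_{s,s''}w^i$ is bounded away from $0$.

After extension to $Z_{s''}$, a subsequence of $w^i$ converges pointwise. By Lemma 2.3, for any $\varepsilon>0$ there is then an index $\alpha$ with $s_\alpha=s''$ and
$$\limsup_i\|w^i-f_\alpha\|_{L^2(p_{s,s''}(x^i))}\le\varepsilon.$$
By (2.3) and (5.4), $\limsup_i|\partial_{v^i}P_{s,s''}w^i|\le\varepsilon/\sqrt{2(s''-s)}$. For small $\varepsilon$ this is a contradiction. $\square$

By (C2) and Lemma 5.1, $\mu_s\ll\mathcal H^k$. Put
$$\rho(y,r)=r^{-k}\mu_s\big(\bar B(y,r)\big),$$
and define $\rho^i$ in the same way from $\mu^i_s$. The $5r$-covering lemma gives
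$$\mathcal H^k\big\{y:\limsup_{r\downarrow0}\rho(y,r)>a\big\}\le C/a\qquad(a>0).\tag{5.5}$$
In particular, $\sup_r\rho(y,r)<\infty$ for $\mu_s$-almost every $y$. A stopping argument turns this upper bound into a lower bound.

**Lemma 5.2.** *For $\mu_s$-almost every $y$, we have $\limsup_{r\downarrow0}\rho(y,r)>0$.*

*Proof.* On the $i$-th flow, consider the continuous process
$$V_t=\eta_{t,s}(X_t)+\frac k2\log(s-t),\qquad V_0=\frac k2\log s<0.$$
Fix $t<s$ and constants $A\ge1$, $K>|V_0|$ and $K'>0$. Let $\theta$ be the minimum of $t$ and the first time at which $V$ reaches $-K$. By (3.4) and (3.1),
$$\mathbb EV_\theta\le V_0+\int_0^t\frac{\mathbb E(D_{t',s}-k)_+}{2(s-t')}\,dt'\le o(1)\qquad(i\to\infty).$$
Since $V_\theta\ge-K$, the Markov inequality gives
$$\mathbb P[V_\theta>K']\le K/K'+o(1).\tag{5.6}$$

Next we bound the measure of a ball from below in terms of $V_\theta$, following the idea of the volume bound in [3, Section 6]. Condition on the path up to time $\theta$, and write $h=h_{\theta,s}(X_\theta,\cdot)$. By (2.5) there is a closed ball $B_*$ of radius $A\sqrt{s-\theta}$ which contains $X_s$ except with conditional probability $H_n/A^2$. Since $X_s$ has conditional law $h\mu_s$, the event
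$$\{X_s\in B_*,\ h(X_s)\,\mu_s(B_*)\le e^{-A}\}$$
has conditional probability at most $e^{-A}$.

The conditional mean of $\log h(X_s)$ is $\eta_{\theta,s}(X_\theta)$. By (2.3), (2.6) and (5.2), the expectation of its conditional variance is at most
$$4\,\mathbb E\Big[(s-\theta)\big(|\nabla_y\log p_{\theta,s}|^2(X_\theta,X_s)+|\nabla\log\mu_s|^2(X_s)\big)\Big]\le C.$$
Thus $\log h(X_s)\le\eta_{\theta,s}(X_\theta)+A$ except with probability $C/A^2$. Combining the three estimates, we find that
$$\rho^i\big(X_s,2A\sqrt{s-\theta}\big)\ge c_Ae^{-V_\theta},\qquad c_A=(2A)^{-k}e^{-2A},$$
except with probability $C/A^2$. Here $C$ depends only on $n$ and $s$.

Put $r_0=2A\sqrt{s-t}$. We distinguish the cases $\theta<t$ and $\theta=t$, and use (5.6). Except with probability $C/A^2+K/K'+o(1)$, one of the following holds:
$$\rho^i(X_s,r)\ge c_Ae^{K}\ \text{ for some }r\in[r_0,2A],\qquad\text{or}\qquad\rho^i(X_s,r_0)\ge c_Ae^{-K'}.$$
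If $y^i\to y$ and $r^i\to r>0$, then $\limsup_i\rho^i(y^i,r^i)\le\rho(y,r)$. So this alternative passes to the limit, and
$$\mu_s\big\{\rho(\cdot,r_0)<c_Ae^{-K'}\big\}\le\frac C{A^2}+\mu_s\Big\{\sup_r\rho(\cdot,r)\ge c_Ae^K\Big\}+\frac K{K'}.$$

This holds for all small $r_0$, because $t<s$ was arbitrary. By Fatou's lemma, the right-hand side also bounds the measure of the set where $\rho(\cdot,r)\to0$ as $r\downarrow0$. It can be made arbitrarily small by choosing first $A$, then $K$, and then $K'$ large. $\square$

*Proof of Theorem 1.1(2) and (3).* By Lemma 5.2 and (5.5), $\mu_s$ is concentrated on a Borel set of $\sigma$-finite $\mathcal H^k$-measure. The same is true of each $\|T_{\mathbf a}\|\le\mu_s$, so these measures are $k$-rectifiable by (C3). By Lemma 5.1, $\mu_s$ is $k$-rectifiable. This proves (2).

For (3), recall that every subsequence has a further subsequence to which the above results apply with the same $k$. The Nash entropy based at $(t,X_t)$ is nonpositive, and therefore
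$$\mathcal N^i(s)\le I_{t,s}-\frac n2\log\frac s{s-t}.$$
If $k<n$, we use (5.1) and let $t\uparrow s$. This shows that $\mathcal N^i(s)\to-\infty$.

Let $k=n$, and suppose that $\mathcal N^i(s_0)\to-\infty$ along a subsequence for some $s_0<1$. Choose $s>s_0$ as at the beginning of this section. By monotonicity, $\mathcal N^i(s)\to-\infty$. By Lemma 5.1 there is a tuple $\mathbf a$ for which $\gamma=\gamma^i_{\mathbf a}$ satisfies $\mathbb E\gamma\ge c>0$ for large $i$.

The Jacobian of $u=u^i_{\mathbf a}:M^i\to\mathbb R^n$ is $\sqrt\gamma$. By the area formula, the image of the measure $\gamma\mu^i_s$ under $u$ has the density
$$q(z)=\sum_{y\in u^{-1}(z)}\sqrt{\gamma(y)}\,\mu^i_s(y).$$
The push-forward of $T^i_{\mathbf a}$ under $u$ is the $n$-current on $\mathbb R^n$ with density $q$. By (5.3) its boundary has bounded mass, so $q$ is bounded in $BV(\mathbb R^n)$ [1, Theorem 3.7]. The Sobolev inequality gives
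$$\int\gamma^{1+1/(2n)}(\mu^i_s)^{1/n}\,d\mu^i_s\le\int q^{1+1/n}\,dz\le C.$$

The event $\{\gamma\ge c/2\}$ has probability at least $c/2$. Hence $\mu^i_s(X_s)\le C$ with probability at least $c/4$. The variance of $\log\mu^i_s(X_s)$ is bounded, by (2.3) and (5.2). It follows that $\mathbb E\log\mu^i_s(X_s)\le C$, which contradicts $\mathcal N^i(s)\to-\infty$. $\square$
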